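\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{The fine geometric expansion of the trace formula in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
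We expand the geometric side of the Arthur--Selberg trace formula in weighted orbital integrals, for every connected reductive group over a global function field of any characteristic.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a global field $F$, and let $J$ be the geometric side of its trace formula. When $F$ is a number field, Arthur \cite{Ar85,Ar86} expressed $J$ in local terms. For a large finite set of places $S$ and a test function $f$ on $G(F_S)$, his \emph{fine geometric expansion} reads
\begin{equation}\label{eq:arthur}
J(f)=\sum_{M}\frac{|W^M|}{|W^G|}\sum_{\gamma}a^M(S,\gamma)\,J_M(\gamma,f).
\end{equation}
Here $M$ runs over the semistandard Levi subgroups, $\gamma$ runs over $M(F)$ up to a form of conjugacy over $F_S$, and $J_M(\gamma,f)$ is a weighted orbital integral \cite{Ar88}. The invariant and stable trace formulas are built on this expansion. Its proof uses the Jordan decomposition, the finiteness of the number of local unipotent orbits, and the convergence theorem of Deligne and Ranga~Rao \cite{RR}.

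In characteristic $p>0$ the first two facts are false, and the classical proof of the third breaks down. Convergence of orbital integrals was proved for inner forms of $\mathrm{GL}_n$ in \cite{DKV}, and by McNinch \cite{Mc} when $p$ is large compared with the rank. Kim and Park \cite{KP} recently treated unitary groups for every $p$. They stress that over a function field a restriction on $p$ cannot be removed by discarding finitely many places.

On the global side, Labesse and Lemaire \cite{LL} established the trace formula over function fields with a \emph{coarse} geometric expansion. Lemaire \cite{Le} decomposed the unipotent contribution according to rational Hesselink strata, and Labesse \cite{La} worked out the case of $\mathrm{SL}_2$. Already for $\mathrm{SL}_2$ with $p=2$, the regular unipotent class breaks into uncountably many orbits over a local field, and Arthur's method does not apply. To our knowledge no fine expansion has been obtained for general $G$, even for good $p$.

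We prove one with no restriction on $G$ or $p$.

\begin{thm*}[Theorem~\ref{th:main}]
Let $G$ be a connected reductive group over a global function field $F$, and let $S$ be a non-empty finite set of places. For each semistandard Levi subgroup $M$ and each geometric conjugacy class $c$ of $M$ meeting $M(F)$, there is an invariant distribution $\sa^M_c$ on $M(F_S)$, carried by $c$, such that
\[
J(f)=\sum_M\frac{|W^M|}{|W^G|}\sum_c J_M(\sa^M_c,f)\qquad\text{for all }f\in C_c^\infty(G(F_S)).
\]
If centralisers in $G$ are smooth, this is an absolutely convergent expansion of the form \eqref{eq:arthur}.
\end{thm*}

The distribution $\sa^M_c$ stands in for the sum of the $a^M(S,\gamma)$ times orbital integrals over the local orbits in $c$. The weighted orbital integral $J_M(\sa^M_c,f)$ is defined by Arthur's limit formula, and the existence of the limit is part of the theorem. The smoothness condition holds when $p$ is \emph{pretty good} for $G$ \cite{He}. This includes general linear and unitary groups for all $p$, symplectic and special orthogonal groups for $p\ne2$, and semisimple groups in very good characteristic.

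The main new idea is the notion of a distribution \emph{carried by} a geometric class (Definition~\ref{def:carried}). Such a distribution need not be a measure. Its size on test functions of level $n$ may grow polynomially in $n$, but it must decay exponentially towards the boundary of the class. We show by counting rational points that the contribution of each class to the trace formula has this property. We then show that the property is strong enough to define weighted orbital integrals, and that these inherit it. This closes Arthur's induction without a rational Jordan decomposition, without finiteness of orbits, and without any local convergence theorem.

Several ingredients are adapted from characteristic $0$. The kernel attached to a geometric class was proposed by Hoffmann \cite{Ho}, and its integrability over number fields is due to Finis and Lapid \cite{FL}; see also \cite{Ch} for $\mathrm{GL}_n$. Proposition~\ref{prop:count} is modelled on \cite[Lemma~4.1]{Ar85}, Lemma~\ref{lem:poles} on \cite[\S4]{Ar88}, and the final induction on \cite[\S8]{Ar85}. As in Arthur's work, the coefficients are determined inductively, and we give a closed formula only for rigid classes. We do not discuss the spectral side.

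\subsection*{Outline of the paper}
We recall truncation in \S\ref{sec:review} and induction of conjugacy classes in \S\ref{sec:classes}. The results are stated in \S\ref{sec:main}. The counting estimates are proved in \S\ref{sec:count} and applied to the trace formula in \S\ref{sec:global}. Weighted orbital integrals are constructed in \S\ref{sec:local}, and \S\ref{sec:proof} completes the proof.

\subsection*{Notation and preliminaries}
From now on $F$ is a global function field with $q$ constants and ad\`ele ring $\A$. We fix a non-empty finite set of places $S$ and put $F_S=\prod_{v\in S}F_v$.

Fix a minimal parabolic subgroup $P_0=M_0N_0$ of $G$, with simple roots $\Delta$. Let $\cL$ be the set of Levi subgroups containing $M_0$. For $M\in\cL$, let $\cF(M)$ be the set of parabolic subgroups containing $M$, and $\cP(M)$ the subset of those with Levi factor $M$. We write $W^M$ for the Weyl group, $A_M$ for the maximal split central torus, and $\fa_M=X_*(A_M)\otimes\mathbb R$. For $P=M_PN_P$ we put $a_P=\dim\fa_{M_P}/\fa_G$ and let $\delta_P$ be the modulus character. If $P$ is standard, $\Delta^P$ is the set of simple roots of $M_P$. The index $P_0$ is shortened to $0$.

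Let $K=\prod K_v$ be a maximal compact subgroup, with each $K_v$ special and in good position relative to $M_0$. It defines $H_P\colon G(\A)\to\fa_{M_P}$, with logarithms to base $q$. Haar measures on $G$, $M$ and $N_P$ give volume $1$ to the intersections with $K$, and the spaces $\fa_M$ carry the measures of a Weyl-invariant inner product. For an $A_G(\A)$-invariant function on $G(F)\bs G(\A)$ we put
\[
\int_{[G]}=\vol\big(\fa_G/H_G(\Xi)\big)^{-1}\int_{G(F)\Xi\bs G(\A)},
\]
where $\Xi\subset A_G(\A)$ is any subgroup which $H_G$ maps isomorphically onto a lattice. A function on $G(F_S)$ is extended to $G(\A)$ by the characteristic function of $K^S$.

Let $K_n\subset K_S$, $n\ge1$, be the principal congruence subgroups defined by $K_v$-stable lattices in a faithful representation. A function has \emph{level} $n$ if it is bi-invariant under $K_n$. If $\phi$ is a regular function, the set $\{|\phi|_v\le q^{-m}\}$ has level $m+O(1)$ on any fixed compact open set. The letters $C$ and $\eps$ denote positive constants which may change from line to line.

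\begin{lem}\label{lem:sublevel}
Let $X$ be a smooth geometrically connected variety over $F_v$, and $\Omega\subset X(F_v)$ a compact open set with a smooth measure. Let $E$ be a finite-dimensional normed space of regular functions on $X$. Then
\[
\vol\{x\in\Omega:|\phi(x)|\le s\|\phi\|\}\ll s^{\eps}\qquad(0\neq\phi\in E,\ s>0).
\]
\end{lem}
\begin{proof}
By compactness we may work near a point of $\Omega$ and near a fixed non-zero $\phi_0\in E$. The germ of $\phi_0$ is non-zero, so in suitable coordinates it has finite order $d$ in the last variable. By Weierstrass preparation, with $\phi$ among the parameters, $\phi$ is a unit times a monic polynomial of degree $d$ in that variable. Such a polynomial has absolute value at most $s$ on a set of measure $\ll s^{1/d}$.
\end{proof}

\section{Review of truncation}\label{sec:review}

We use reduction theory and Arthur's combinatorial identities \cite{Ar78,Ar81}; see \cite{LL} for function fields. Fix $v\in S$ and a uniformiser $\varpi_v$. An element $a=\lambda(\varpi_v)$, with $\lambda\in X_*(A_0)$, is called \emph{dominant} if $h_\alpha(a):=\log_q|\alpha(a)|_v\ge0$ for all $\alpha\in\Delta$. For $T\in\fa_0$ put $d(T)=\min_{\alpha\in\Delta}\alpha(T)$. We call $T$ \emph{large} if $d(T)$ is large.

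\begin{enumerate}
\item[(R1)] There is a compact set $\Omega_0\subset P_0(\A)$ such that the sets $\Omega_0aK$, with $a$ dominant, cover $G(F)\bs G(\A)$. We have $\vol(\Omega_0aK)\ll\delta_0(a)^{-1}$, and $a^{-1}\Omega_0aK$ stays in a fixed compact set.
\item[(R2)] For each compact $\omega\subset G(\A)$ there is $t_0$ with the following property. Let $a$ be dominant, and let $P$ be standard with $h_\alpha(a)\ge t_0$ for all $\alpha\notin\Delta^P$. Then every $\gamma\in G(F)$ with $a^{-1}\gamma a\in\omega$ lies in $P(F)$.
\end{enumerate}

Let $\tau_P^Q$, $\hat\tau_P^Q$ and $\sigma_{P_1}^{P_2}$ be Arthur's characteristic functions of cones, and write $\chi^P(x,T)$ for his function $F^P(x,T)$. The support of $\chi^G(\cdot,T)$ is covered by $\ll(1+|T|)^C$ of the sets in (R1), modulo the centre. Given left $P(F)$-invariant functions $\cK_P$, indexed by the standard parabolic subgroups, put
\begin{equation}\label{eq:kernel}
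\kappa^T(x)=\sum_P(-1)^{a_P}\sum_{\delta\in P(F)\bs G(F)}\hat\tau_P(H_P(\delta x)-T)\,\cK_P(\delta x).
\end{equation}

\begin{enumerate}
\item[(R3)] For large $T$, the difference $\kappa^T(x)-\chi^G(x,T)\cK_G(x)$ is the sum over $P_1\subsetneq P_2$ and $\delta\in P_1(F)\bs G(F)$ of the values at $\delta x$ of
\[
\chi^{P_1}(x,T)\,\sigma_{P_1}^{P_2}(H_{P_1}(x)-T)\sum_{P_1\subset P\subset P_2}(-1)^{a_P}\cK_P(x).
\]
Modulo $P_1(F)N_{P_2}(\A)$ and $K$, the support of $\chi^{P_1}\sigma_{P_1}^{P_2}$ is covered by sets as in (R1) for the group $M_{P_2}$. For the elements $a$ that occur, $h(a):=\max\{h_\alpha(a):\alpha\in\Delta^{P_2}\smallsetminus\Delta^{P_1}\}$ satisfies
\[
h(a)\ge d(T)-O(1),\qquad |H_0(a)|\ll 1+|T|+h(a)\quad\text{in }\fa_0/\fa_G.
\]
\end{enumerate}

The function $\Gamma_Q(H,X)=\sum_{R\supset Q}(-1)^{a_R}\tau_Q^R(H)\hat\tau_R(H-X)$ is compactly supported in $H\in\fa_{M_Q}/\fa_G$, and
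\begin{equation}\label{eq:Gamma}
\hat\tau_P(H-X)=\sum_{Q\supset P}(-1)^{a_Q}\hat\tau_P^Q(H)\,\Gamma_Q(H,X).
\end{equation}
Put $V_Q(X)=\int\Gamma_Q(H,X)\,dH$. A family $Y=(Y_P)_{P\in\cP(M)}$ in $\fa_M$ is \emph{orthogonal} if the difference for two adjacent parabolic subgroups is a multiple of the coroot separating them. Let $\vol_M(Y)$ be the polynomial in the differences $Y_P-Y_{P'}$ which gives the volume of the convex hull when these multiples are positive. Let $\vol_M^Q$ be its analogue for the subfamily of $P\subset Q$. By \cite[Lemma~6.3]{Ar81},
\begin{equation}\label{eq:product}
\vol_M(Y+X)=\sum_{Q\in\cF(M)}\vol_M^Q(Y)\,V_Q(X_Q),
\end{equation}
where $X_Q$ is the projection to $\fa_{M_Q}$ of $X_P$ for any $P\subset Q$. Finally, for a function $f$ on $G(F_S)$ and $y\in G(F_S)$, put $f^y(g)=f(ygy^{-1})$ and
\[
f_{Q,y}(m)=\delta_Q(m)^{1/2}\int_{K_S}\int_{N_Q(F_S)}f(k^{-1}m\nu k)\,V_Q(-H_Q(ky))\,d\nu\,dk .
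\]

\section{Geometric conjugacy classes and induction}\label{sec:classes}

Let $\cC(G)$ be the set of $G(\overline F)$-conjugacy classes that meet $G(F)$. Each $c\in\cC(G)$ is a smooth locally closed $F$-subvariety of $G$. We write $\bar c$ for its closure and $\partial c=\bar c\smallsetminus c$.

Each fibre of $G\to G/\!/G$ is a finite union of geometric classes, by Lusztig's theorem \cite{Lu} and the Jordan decomposition over $\overline F$. The rational points of $G/\!/G$ are discrete in its ad\`elic points. Hence the elements of $G(F)$ that have an ad\`elic conjugate in a given compact set lie in finitely many geometric classes.

Let $P\in\cP(M)$ and $c\in\cC(M)$. The irreducible variety $cN_P$ lies in one fibre of $G\to G/\!/G$, so a unique geometric class $I(c)=I_M^G(c)$ meets it in a dense open set. This class meets $\mu N_P$ densely for every $\mu\in c$. In particular it lies in $\cC(G)$, and we also denote it by $I(\mu)$. Induction is transitive and has finite fibres. It is independent of $P$, and
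\begin{equation}\label{eq:dim}
\dim I(c)=\dim c+2\dim N_P .
\end{equation}
The last two statements are proved in \cite{LS} for unipotent classes in any characteristic. The general case follows by passing, over $\overline F$, to the connected centraliser of the semisimple part. We call a class \emph{rigid} if it is not induced from $\cC(M)$ for any $M\in\cL$ other than $G$.

For each $c\in\cC(G)$, fix a basis $(\phi_{c,i})$ of a finite-dimensional conjugation-stable subspace of $F[G]$ that generates the ideal of $\partial c$. For $g\in G(F_S)$ put
\[
\rho_{c,v}(g)=\max_i|\phi_{c,i}(g_v)|_v,\qquad \rho_c(g)=\min\big(1,\min_{v\in S}\rho_{c,v}(g)\big).
\]
Conjugation by a compact set changes these functions by bounded factors.

\begin{defn}\label{def:carried}
A distribution $D$ on $G(F_S)$ is \emph{carried by $c$} if it is supported on $\bar c(F_S)$ and has the following property. For each compact set $\omega$ there are $C,\eps>0$ such that
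\begin{equation}\label{eq:carried}
|D(f)|\le C\,n^C q^{-\eps m}\,\|f\|_\infty
\end{equation}
whenever $0\le m\le n$ and $f$ has level $n$ and support in $\omega\cap\{\rho_c\le q^{-m}\}$.
\end{defn}

Such a distribution is determined by its restriction to $c(F_S)$, because \eqref{eq:carried} gives
\begin{equation}\label{eq:pv}
D(f)=\lim_{m\to\infty}D\big(f\cdot\mathbf 1_{\{\rho_c>q^{-m}\}}\big).
\end{equation}
Note also that, for $f$ of level $n$, we may discard the $K_n$-cosets that miss $\bar c(F_S)$. So $\|f\|_\infty$ in \eqref{eq:carried} may be replaced by the supremum over $\bar c(F_S)$.

\section{Main results}\label{sec:main}

For $f\in C_c^\infty(G(\A))$ and $c\in\cC(G)$, put
\[
\cK_{P,c}(x)=\sum_{\mu\in M_P(F),\ I(\mu)=c}\ \int_{N_P(\A)}f(x^{-1}\mu\nu x)\,d\nu ,
\]
where in this formula $N_P(F)\bs N_P(\A)$ has volume $1$. Let $\kappa_c^T$ be the corresponding function \eqref{eq:kernel}, and put $J_c^T(f)=\int_{[G]}\kappa_c^T$. Only finitely many $\kappa^T_c$ are non-zero. Their sum is Arthur's truncated kernel, whose integral $J^T(f)$ is the geometric side of the trace formula.

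Over a function field $J^T(f)$ is not a polynomial in $T$. We say that a function of large $T$ is a \emph{quasi-polynomial} if, for some rational lattice $\Lambda\subset\fa_0$, it agrees on each coset $T+\Lambda$ with a polynomial $p_T$ of bounded degree. Its \emph{polynomial part} is the mean of $p_T$ over $T\in\fa_0/\Lambda$, which does not depend on $\Lambda$. Let $T_0$ be Arthur's point \cite[Lemma~1.1]{Ar81}. We let $J_c(f)$ and $J(f)=\sum_cJ_c(f)$ be the values at $T_0$ of the polynomial parts of $J_c^T(f)$ and $J^T(f)$. The analogous objects for $L\in\cL$ carry a superscript $L$.

\begin{thm}\label{th:global}
Let $c\in\cC(G)$.
\begin{enumerate}
\item For each compact $\omega\subset G(\A)$ there are $C,\eps>0$ such that
\[
\int_{[G]}\big|\kappa_c^T(x)-\chi^G(x,T)\cK_{G,c}(x)\big|\,dx\le C\|f\|_\infty(1+|T|)^Cq^{-\eps d(T)}
\]
whenever $f$ is supported in $\omega$ and bi-invariant under $K_nK^S$, and $d(T)\ge Cn$.
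\item The function $J_c^T(f)$ is a quasi-polynomial in $T$. For $f\in C_c^\infty(G(F_S))$ and $y\in G(F_S)$,
\[
J_c(f^y)=\sum_{Q\in\cF(M_0)}\frac{|W^{M_Q}|}{|W^G|}\sum_{c'\in\cC(M_Q),\ I(c')=c}J^{M_Q}_{c'}(f_{Q,y}).
\]
\item The distribution $J_c$ on $G(F_S)$ is carried by $c$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:rigid}
The integral $\int_{[G]}\sum_{\gamma\in c(F)}|f(x^{-1}\gamma x)|\,dx$ is finite for every $f\in C_c^\infty(G(\A))$ if and only if $c$ is rigid.
\end{cor}

We next define weighted orbital integrals. Let $M\in\cL$ and $c\in\cC(M)$. Let $\Sigma$ be the set of primitive characters of $A_M$ that are positive multiples of roots, and let $\Sigma_P$ be the subset determined by $P\in\cP(M)$. Put $t_\beta(a)=\beta(a)-1$. In Lemma~\ref{lem:poles} we attach to $c$ vectors $r_\beta=-r_{-\beta}\in\fa_M$, proportional to the coroots. For $a\in A_M(F_S)$ close to $1$, with every $t_\beta(a)$ invertible, and for $x\in G(F_S)$, consider the orthogonal family
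\[
Y_P(a,x)=-H_P(x)+\tfrac12\sum_{\beta\in\Sigma_P}\log_q|t_\beta(a)|_S\cdot r_\beta .
\]
The determinant $\mathsf d(a)=\det(1-\Ad(a\mu)\mid\mathfrak g/\mathfrak m)$ is independent of $\mu\in\bar c$, and it is invertible for such $a$. For an invariant distribution $D$ on $M(F_S)$ supported on $\bar c(F_S)$, put
\[
J_M(D,a,f)=|\mathsf d(a)|_S^{1/2}\int_{M(F_S)\bs G(F_S)}D\big(\mu\mapsto f(x^{-1}a\mu x)\big)\,\vol_M(Y(a,x))\,dx .
\]
The integrand is locally constant and compactly supported.

\begin{thm}\label{th:local}
Let $D$ be an invariant distribution on $M(F_S)$ carried by $c$. Then the limit
\[
J_M(D,f)=\lim_{a\to1}J_M(D,a,f)
\]
exists for all $f\in C_c^\infty(G(F_S))$. The distribution $J_M(D,\cdot)$ is carried by $I(c)$, and
\[
J_M(D,f^y)=\sum_{Q\in\cF(M)}J_M^{M_Q}(D,f_{Q,y}).
\]
\end{thm}

We have $J_G(D,f)=D(f)$. When $D$ is an invariant measure on the $M(F_S)$-orbit of $\gamma$, we write $J_M(\gamma,f)$ for $J_M(D,f)$. Up to a constant factor this is the definition in \cite[\S5]{Ar88}, with $t_\beta(a)$ in place of $a^\beta-a^{-\beta}$.

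\begin{thm}\label{th:main}
There are unique invariant distributions $\sa_c^M$ on $M(F_S)$, for $M\in\cL$ and $c\in\cC(M)$, such that $\sa^M_c$ is carried by $c$ and
\begin{equation}\label{eq:fine}
J_e^L(f)=\sum_{M\in\cL,\ M\subset L}\frac{|W^M|}{|W^L|}\sum_{c\in\cC(M),\ I_M^L(c)=e}J_M^L(\sa_c^M,f)
\end{equation}
for all $L\in\cL$, $e\in\cC(L)$ and $f\in C_c^\infty(L(F_S))$. They have the following properties.
\begin{enumerate}
\item For each $f\in C_c^\infty(G(F_S))$, only finitely many $J_M(\sa^M_c,f)$ are non-zero, and
\[
J(f)=\sum_{M\in\cL}\frac{|W^M|}{|W^G|}\sum_{c\in\cC(M)}J_M(\sa_c^M,f).
\]
\item If $c\in\cC(M)$ is rigid, then $\sa_c^M(f)=\int_{[M]}\sum_{\gamma\in c(F)}f(x^{-1}\gamma x)\,dx$.
\item If the elements of $c$ have smooth centralisers in $M$, then there are constants $a^M(S,\gamma)$ such that
\[
J_M(\sa_c^M,f)=\sum_\gamma a^M(S,\gamma)\,J_M(\gamma,f).
\]
Here $\gamma$ runs over a set of $M(F_S)$-conjugacy classes that meet $c(F)$. Each $J_M(\gamma,f)$ is given by an absolutely convergent integral, and the sum converges absolutely.
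\end{enumerate}
\end{thm}

For unitary groups the sum in (3) is finite, since a geometric class contains finitely many local conjugacy classes \cite[\S3]{KP}.

\section{Rational points near the boundary of a class}\label{sec:count}

Fix $v\in S$. The results of this section will also be applied to Levi subgroups of $G$.

\begin{lem}\label{lem:lattice}
Let $P=MN$ be a standard parabolic subgroup, and give $N(F)\bs N(\A)$ volume $1$. There is $0<\eta<1$ such that the following hold for all sufficiently large $t$ and all dominant $a$ with $h_\alpha(a)\ge t$ for $\alpha\notin\Delta^P$.
\begin{enumerate}
\item If $\varphi\in C_c^\infty(N(\A))$ is right invariant under $N(\A)\cap K_nK^S$ and $n\le\eta t$, then
\[
\sum_{\nu\in N(F)}\varphi(a^{-1}\nu a)=\delta_P(a)\int_{N(\A)}\varphi .
\]
\item Fix a compact set $\Omega\subset N(\A)$ and a finite-dimensional normed subspace $E\subset F_v[N]$. For $0\ne\phi\in E$, the number of $\nu\in N(F)$ with
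\[
a^{-1}\nu a\in\Omega\quad\text{and}\quad|\phi(a^{-1}\nu a)|_v\le q^{-\eta t/2}\|\phi\|
\]
is $\ll\delta_P(a)q^{-\eps t}$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $U=a(N(\A)\cap K_nK^S)a^{-1}$. The group $N$ has an $A_0$-stable central filtration $(N_i)$ whose quotients $V_i$ are vector groups, on which $A_0$ acts linearly through roots. Each map $N_i\to V_i$ has a section, as a morphism of varieties, sending $0$ to $1$. Hence the image of $U\cap N_i(\A)$ in $V_i(\A)$ contains a sum of ad\`elic lattices of rank one and degree at least $t-Cn$. For small $\eta$, the Riemann--Roch theorem shows that this image surjects onto $V_i(F)\bs V_i(\A)$. Therefore $N(F)U=N(\A)$. Every coset of $U$ then contains exactly $\vol(U)$ rational points, which proves (1).

For (2), we may assume that $\Omega$ is right invariant under $N(\A)\cap K$. The set $\Omega\cap\{|\phi|_v\le q^{-\eta t/2}\|\phi\|\}$ has level $\eta t/2+O(1)$, uniformly in $\phi$. Apply (1) to its characteristic function, and then Lemma~\ref{lem:sublevel}.
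\end{proof}

It follows that, for compact $\omega\subset G(\A)$ and dominant $a$,
\begin{equation}\label{eq:trivial}
\#\{\gamma\in G(F):a^{-1}\gamma a\in\omega\}\ll\delta_0(a).
\end{equation}
Indeed, take $P$ with $\Delta^P=\{\alpha:h_\alpha(a)<t_0\}$ for a large constant $t_0$. By (R2), $\gamma=\mu\nu\in M_P(F)N_P(F)$. There are boundedly many $\mu$, and for each of them Lemma~\ref{lem:lattice}(1) allows $\ll\delta_P(a)$ values of $\nu$.

The next result improves \eqref{eq:trivial} near the boundary of a class.

\begin{prop}\label{prop:count}
Let $c\in\cC(G)$ and let $\omega\subset G(\A)$ be compact. For dominant $a$ and $m\ge0$,
\[
\#\{\gamma\in c(F):a^{-1}\gamma a\in\omega,\ \rho_{c,v}(a^{-1}\gamma a)\le q^{-m}\}\ll\delta_0(a)\,q^{-\eps m}.
\]
\end{prop}
\begin{proof}
By \eqref{eq:trivial} we may assume that $m$ is large. Let $r=|\Delta|$, and let $B$ be a large constant to be fixed below. One of the $r+1$ intervals $[mB^{-j-1},mB^{-j})$, $0\le j\le r$, contains none of the numbers $h_\alpha(a)$. Write it as $[t/B,t)$, so that $mB^{-r}\le t\le m$. Let $P=MN$ be the standard parabolic subgroup with $\Delta^P=\{\alpha:h_\alpha(a)<t/B\}$. Then $h_\alpha(a)\ge t$ for $\alpha\notin\Delta^P$.

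By (R2), each $\gamma$ to be counted is of the form $\mu\nu\in M(F)N(F)$. By \eqref{eq:trivial} for $M$, there are $\ll\delta_0(a)/\delta_P(a)$ possibilities for $\mu$. Fix one, and put $\mu'=a^{-1}\mu a$. Since $\mu N$ meets $c$, the functions $\phi_{c,i}(\mu'\,\cdot)$ on $N$ are not all zero. They lie in a fixed finite-dimensional space $E$. We claim that one of them has norm $\gg q^{-Ct/B}$, with $C$ independent of $B$.

The coordinates of these functions in a basis of $E$ are the values at $\mu'$ of certain regular functions on $M$, defined over $F$. The span of the latter is stable under conjugation by $A_0$, so it has a basis of eigenvectors $\psi_j$. Their weights are integral combinations of $\Delta^P$, whence
\[
|\psi_j(\mu')|_v\ge q^{-Ct/B}|\psi_j(\mu)|_v .
\]
Some $\psi_j(\mu)$ is a non-zero element of $F$. Away from $v$ we have $\mu=\mu'$, which lies in a fixed compact set. So the product formula gives $|\psi_j(\mu)|_v\gg1$, and the claim follows.

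Let $\phi\in E$ be the function provided by the claim, and take $B\ge4C$. For large $m$, every $\nu$ to be counted satisfies
\[
|\phi(a^{-1}\nu a)|_v\le q^{-t}\le q^{-\eta t/2}\|\phi\| .
\]
If $P=G$ this is impossible, as $\phi$ is a non-zero constant. Otherwise Lemma~\ref{lem:lattice}(2) leaves $\ll\delta_P(a)q^{-\eps t}$ values of $\nu$. Since $t\ge mB^{-r}$, the proposition follows.
\end{proof}

\section{The contribution of a geometric class}\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{th:global}(1)]
Fix $P_1\subsetneq P_2$ in (R3). For $P\subset P_2$ the function $\cK_{P,c}$ is left $N_{P_2}(\A)$-invariant. We integrate $f$ over $N_{P_2}(\A)$ and use the Iwasawa decomposition, which cancels the resulting factor $\delta_{P_2}$. We are left with the kernels of $M_{P_2}$ for functions which, like $f$, have support in a fixed compact set, level $n+O(1)$, and supremum $\ll\|f\|_\infty$. They are evaluated at points $ay$, with $a$ as in (R3) and $y$ in a fixed compact set. After enlarging $S$ once, we may absorb conjugation by $y$ into the function.

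For the rest of this proof, unipotent radicals and modulus characters are taken in $M_{P_2}$. Choose $\alpha\in\Delta^{P_2}\smallsetminus\Delta^{P_1}$ with $h_\alpha(a)=h(a)$. The parabolic subgroups between $P_1$ and $P_2$ fall into pairs $P'\subset P$ with $\Delta^P=\Delta^{P'}\sqcup\{\alpha\}$, and the two members of a pair have opposite signs. We claim that
\begin{equation}\label{eq:pair}
|\cK_{P,c}-\cK_{P',c}|(ay)\ll\|f\|_\infty\,\delta_0(a)\,q^{-\eps h(a)} .
\end{equation}

Put $N'=N_{P'}\cap M_P$. By (R2) for $M_P$, only elements $\mu\nu\in M_{P'}(F)N'(F)$ contribute to $\cK_{P,c}(ay)$. Since $h(a)\ge d(T)-O(1)$ and $d(T)\ge Cn$, Lemma~\ref{lem:lattice}(1) allows us to replace the integral over $N'(\A)$ in $\cK_{P',c}(ay)$ by the sum over $N'(F)$. The two kernels are then sums of the same terms, each $\ll\|f\|_\infty\delta_P(a)$. The first is over the pairs $(\mu,\nu)$ with $I(\mu\nu)=c$, and the second over those with $I(\mu)=c$.

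Let $c'\in\cC(M_P)$ be the class induced from $\mu$. Only finitely many $c'$ occur. By transitivity of induction, the two conditions agree when $\mu\nu\in c'$. For all other $\nu$ we have $\mu\nu\in\partial c'$. So $a^{-1}\nu a$ is a zero of the functions $\phi_{c',i}(a^{-1}\mu a\,\cdot)$ on $N'$, which are not all zero and lie in a fixed finite-dimensional space. By Lemma~\ref{lem:lattice}(2), the number of such $\nu$ in the support is $\ll(\delta_{P'}/\delta_P)(a)\,q^{-\eps h(a)}$. By \eqref{eq:trivial} for $M_{P'}$, the number of $\mu$ is $\ll(\delta_0/\delta_{P'})(a)$. This proves \eqref{eq:pair}.

The set of points $ay$ with a given $a$ has volume $\ll\delta_0(a)^{-1}$. By (R3), the number of $a$ with $h(a)\le s$ is $\ll(1+|T|+s)^C$ modulo the centre, and $h(a)\ge d(T)-O(1)$. Summing \eqref{eq:pair} over $a$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:global}(2)]
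We follow \cite[\S\S2--3]{Ar81}, keeping track of lattices. Let $Q$ be standard, $\varphi\in C_c^\infty(M_Q(\A))$ and $H\in H_Q(G(\A))$. Let $j_Q^T(\varphi;H)$ be the integral of $\sum_{I(c')=c}\kappa_{c'}^{M_Q,T}$ over the fibre of $H_Q$ above $H$ in $M_Q(F)\bs M_Q(\A)$. It converges by (1), is periodic in $H$, and depends only on $T$ modulo $\fa_{M_Q}$.

Put $f_{Q,k}(m)=\delta_Q(m)^{1/2}\int_{N_Q(\A)}f(k^{-1}m\nu k)\,d\nu$. Substitute \eqref{eq:Gamma} in \eqref{eq:kernel}, and use transitivity of induction and the Iwasawa decomposition. For $T$ and $T+X$ large, this gives
\begin{align}
J_c^{T+X}(f)&=\sum_Q\int_K{\sum_H}'\,\Gamma_Q(H-T,X)\,j_Q^T(f_{Q,k};H)\,dk,\label{eq:varT}\\
J_c^{T}(f^y)&=\sum_Q\int_K{\sum_H}'\,\Gamma_Q(H-T,-H_Q(ky))\,j_Q^T(f_{Q,k};H)\,dk.\label{eq:vary}
\end{align}
Here $Q$ is standard, and $\sum'$ is the sum modulo $H_G(\Xi)$ divided by $\vol(\fa_G/H_G(\Xi))$.

Insert a factor $q^{\lambda(H)}$ in \eqref{eq:varT}, with $\lambda$ a complex linear form on $\fa_{M_Q}/\fa_G$, and expand $\Gamma_Q$ as a sum over $R\supset Q$. Suppose that $X$ lies in a sufficiently sparse rational lattice $\Lambda$. Then the term for $R$ is $q^{\lambda(X_R)}$ times a product of geometric series independent of $X$, convergent when $-\operatorname{Re}\lambda$ is in the positive chamber. The total is entire in $\lambda$. Its value at $\lambda=0$ is therefore a polynomial in $X\in\Lambda$ of degree at most $a_Q$. So $J^T_c(f)$ is a quasi-polynomial. The same argument applies to each $j_Q^T(\varphi;H)$.

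Now consider the term for $Q$ in \eqref{eq:vary}, and split $T$ into its components in $\fa_{M_Q}$ and in the orthogonal complement. The term is periodic in the first component and a quasi-polynomial in the second. Averaging over the first component replaces $\sum'_H\Gamma_Q\,j_Q^T$ by
\[
V_Q(-H_Q(ky))\sum_{I(c')=c}J_{c'}^{M_Q,T}(f_{Q,k}),
\]
by our normalisation of $\int_{[M_Q]}$. Taking polynomial parts at $T_0$, we obtain
\[
J_c(f^y)=\sum_{Q\ \mathrm{standard}}\ \sum_{I(c')=c}J_{c'}^{M_Q}(f_{Q,y}).
\]
The choice of $T_0$ makes the inner sum invariant under conjugation of $Q$ by $W^G$. This is the change of variables in \cite[\S\S2--3]{Ar81}. It applies here because it acts on $T$ by rational affine maps, which commute with taking polynomial parts, and because induction does not depend on the parabolic subgroup. Each standard $Q$ has $|W^G|/|W^{M_Q}|$ conjugates in $\cF(M_0)$, and the formula follows.
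\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:global}(3)]
If $f$ vanishes on $\bar c(F_S)$, then every $\cK_{P,c}$ vanishes. So $J_c$ is supported on $\bar c(F_S)$.

Let $f$, $m$ and $n$ be as in Definition~\ref{def:carried}. Apply (R1) and Proposition~\ref{prop:count} at each $v\in S$ to get
\[
\int_{[G]}\chi^G(x,T)\,|\cK_{G,c}(x)|\,dx\ll\|f\|_\infty(1+|T|)^Cq^{-\eps m}.
\]
Choose $T_1$ with $d(T_1)$ a sufficiently large multiple of $n$, and with $|T_1|\ll n$. Since $m\le n$, part (1) gives
\[
|J_c^T(f)|\ll\|f\|_\infty\,n^Cq^{-\eps m}
\]
for all $T$ within any fixed distance of $T_1$. Each polynomial $p_T$ has bounded degree, and so is determined by boundedly many of these values. Extrapolating from $T_1$ to $T_0$ loses a factor $\ll n^C$. This proves \eqref{eq:carried}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
If $c$ is rigid, then $\kappa_c^T=\cK_{G,c}$, and we apply Theorem~\ref{th:global}(1) to $|f|$.

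Otherwise, let $d>0$ be the largest value of $a_Q$ for which $c$ is induced from $\cC(M_Q)$. For $a_Q=d$, the classes of $M_Q$ that induce $c$ are rigid. Hence $j_Q^T(f_{Q,k};H)\ge0$ for $f\ge0$, and one of these integrals is positive if $f$ is positive on a large enough compact set. The part of degree $d$ of \eqref{eq:varT} is then a non-zero combination of the $V_Q(X)$, $a_Q=d$, with non-negative coefficients. It is positive on the open positive chamber. So $J_c^{T+X}(f)$ is unbounded along a ray in that chamber, and $\int_{[G]}\cK_{G,c}$ diverges by Theorem~\ref{th:global}(1).
\end{proof}

\section{Weighted orbital integrals}\label{sec:local}

Fix $M\in\cL$ and $c\in\cC(M)$. For $\beta\in\Sigma$, the kernel of $\beta$ is the torus $A_{L_\beta}$ of a Levi subgroup $L_\beta\supset M$. The components of the divisor $\{\mathsf d=0\}$ that pass through $1$ are among these kernels. Let $A^\circ$ be an affine open neighbourhood of $1$ in $A_M$, defined over $F$, which meets no other component. Let $A'\subset A^\circ$ be the complement of all the $\ker\beta$. For $P\in\cP(M)$ and $(a,\mu,\nu)\in A'\times\bar c\times N_P$, there is a unique $u=u(a,\mu,\nu)\in N_P$ with
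\[
u^{-1}a\mu u=a\mu\nu ,
\]
and $u$ is a morphism of varieties.

\begin{lem}\label{lem:poles}
There are rational vectors $r_\beta=-r_{-\beta}$ in $\fa_M$, orthogonal to $\fa_{L_\beta}$ and defined in terms of $c$ and the group $L_\beta$ alone, with the following property. Let $P,P'\in\cP(M)$. Let $\xi\ne0$ be a vector in a representation of $G$ over $F$, on which $P'$ acts by a character $\lambda$. Assume that $\lambda(r_\beta)\in\mathbb Z$ for all $\beta$. Then
\[
W(a,\mu,\nu)=\prod_{\beta\in\Sigma_{P'}\smallsetminus\Sigma_P}t_\beta(a)^{\lambda(r_\beta)}\cdot u(a,\mu,\nu)^{-1}\xi
\]
is regular on $A^\circ\times\bar c\times N_P$, and is not identically zero on $\{1\}\times c\times N_P$.
\end{lem}
\begin{proof}
We work over $\overline F$. The variety
\[
\cX_P=\{(a,gP,y)\in A^\circ\times G/P\times G:\ g^{-1}yg\in a\,c\,N_P\}
\]
is smooth over $A^\circ$ with irreducible fibres. Let $Z_P$ be its fibre over $1$. A character $\lambda$ of $M$ defines a line bundle $\mathcal E_P(\lambda)$ on $\cX_P$, pulled back from $G/P$. Over $A'$ we have $\cX_P\cong G\times^M(A'\times c)$. This gives $G$-equivariant birational maps $\theta\colon\cX_P\dashrightarrow\cX_{P'}$, together with isomorphisms $\iota_\lambda\colon\mathcal E_P(\lambda)\to\theta^*\mathcal E_{P'}(\lambda)$ over $A'$. Both are compatible with composition.

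We claim that $\theta$ is defined at the generic point of $Z_P$ and sends it to that of $Z_{P'}$, and that $\prod_{\beta\in\Sigma_{P'}\smallsetminus\Sigma_P}t_\beta^{\lambda(r_\beta)}\cdot\iota_\lambda$ is regular and invertible there.

First suppose that $G=L_\beta$ and $\Sigma_{P'}=\{\beta\}$. Since $\beta$ is primitive, $A_M\cong A_G\times\mathbb G_m$. The central factor $A_G$ splits off from the whole construction, so we may replace $A_M$ by $\mathbb G_m$. Then $Z_P$ is a divisor with local equation $t_\beta$. The variety obtained from $\cX_{P'}$ by replacing $c$ with $\bar c$ is proper over $A^\circ\times G$. By the valuative criterion, $\theta$ extends at the generic point of $Z_P$ to a map into this variety, compatible with the projections to $G$. By \eqref{eq:dim}, the image of $Z_P$ in $G$ has dimension $\dim Z_P=\dim Z_{P'}$. So $\theta(Z_P)$ is dense in the irreducible fibre over $1$, which is the closure of $Z_{P'}$. The same holds for $\theta^{-1}$, so $\theta$ is a local isomorphism at the generic point of $Z_P$.

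The order of the pole of $\iota_\lambda$ along $Z_P$ is linear in $\lambda$, and it vanishes for characters of $G$. We define $r_\beta$ by requiring this order to be $\lambda(r_\beta)$ for every $F$-rational character $\lambda$ of $M$. Exchanging $P$ and $P'$ gives $r_{-\beta}=-r_\beta$. This proves the claim in the present case.

Next let $G$ be arbitrary, and let $P$ and $P'$ be adjacent, separated by $\beta$. Let $Q$ be the parabolic subgroup they generate, whose Levi factor is $L_\beta$. Near $a=1$, the variety $\cX_P$ is a homogeneous bundle over $G/Q$ with fibre $\cX^{L_\beta}_{P\cap L_\beta}\times N_Q$. The maps $\theta$ and $\iota_\lambda$ are induced by those for $L_\beta$, so the claim holds here too. The general case follows by composing along a minimal gallery from $P$ to $P'$.

The open set on which the claim holds is $G$-stable. So it meets the part of $Z_P$ where $gP=P$, which is $\{1\}\times c\times N_P$. On the subvariety $gP=P$, the bundle $\mathcal E_P(\lambda)$ has a tautological trivialising section. The map $\iota_\lambda$ sends this section to $u^{-1}\xi$, when $\mathcal E_{P'}(\lambda)$ is embedded in the given representation. Thus $W$ is regular and non-zero at some point of $\{1\}\times c\times N_P$.

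Finally, write $W=\sum_iw_i(a)g_i(\mu,\nu)$, with $w_i$ regular on $A'$ and with the $g_i$ regular and linearly independent on $\bar c\times N_P$. A pole of some $w_i$ along $\ker\beta$ would give a pole of $W$ along $\ker\beta\times c\times N_P$, which contains the point just found. So every $w_i$ is regular on $A^\circ$.
\end{proof}

The weights will involve the logarithms of the functions $W$, which are unbounded. The next lemma lets us pair them with a distribution that is not a measure.

\begin{lem}\label{lem:noconc}
Let $D$ be an invariant distribution on $M(F_S)$ carried by $c$, and let $v\in S$. Let $X$ be a smooth geometrically connected $F$-variety. Let $W$ be a vector-valued regular function on $A^\circ\times\bar c\times X$ that is not identically zero on $\{1\}\times c\times X$. Fix a compact subset of $M(F_S)\times X(F_S)$. Then for all $a$ in a fixed neighbourhood of $1$ and $0\le j\le n$,
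\[
\Big|D\Big(\int_{X(F_S)}\Phi(\cdot,x)\,dx\Big)\Big|\ll n^Cq^{-\eps j}\|\Phi\|_\infty .
\]
Here $\Phi$ is any test function supported in the given compact set, of level $n$ in the first variable, such that $\Phi(\mu,x)=0$ whenever $\mu\in\bar c(F_S)$ and $\|W(a,\mu,x)\|_v>q^{-j}$.
\end{lem}
\begin{proof}
Expand $W(a,g^{-1}\mu g,x)$ in linearly independent functions of $(g,x)\in M\times X$. The coefficients are regular functions of $(a,\mu)$. Their common zero locus is closed, is stable under conjugation, and does not contain $\{1\}\times c$. As $c$ is a single orbit, after shrinking $A^\circ$ this locus lies in $A^\circ\times\partial c$. By the Nullstellensatz, the largest coefficient is $\gg\rho_c(\mu)^C$ at $v$, uniformly for $a$ near $1$ and $\mu$ in a compact subset of $\bar c(F_S)$.

We may assume $\|\Phi\|_\infty=1$. Let $\psi$ be the average of $\int\Phi(\cdot,x)\,dx$ under conjugation by $K_S\cap M(F_S)$. It has level $n$, and we must bound $D(\psi)$. Lemma~\ref{lem:sublevel} on $M\times X$ gives
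\[
|\psi(\mu)|\ll\min\Big(1,\big(q^{-j}\rho_c(\mu)^{-C}\big)^{\eps}\Big)\qquad(\mu\in\bar c(F_S)).
\]
Put $m=j/2C$, where we may take $C\ge1$. On the set $\{\rho_c>q^{-m}\}$ we have $|\psi|\ll q^{-\eps j/2}$, and we apply \eqref{eq:carried} with $0$ in place of $m$. On the complement we have $|\psi|\ll1$, and we apply \eqref{eq:carried} as it stands. Both pieces have level $n+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Fix $P=MN\in\cP(M)$. Write $x=uk$ in the definition of $J_M(D,a,f)$, and change variables from $u$ to $\nu$. We obtain $J_M(D,a,f)=D(\Psi_a)$, where for $\mu$ near $\bar c(F_S)$
\begin{equation}\label{eq:Psi}
\Psi_a(\mu)=\delta_P(a\mu)^{1/2}\int_{K_S}\int_{N(F_S)}f(k^{-1}a\mu\nu k)\,w(a,\mu,\nu)\,d\nu\,dk
\end{equation}
and $w=\vol_M(Y(a,u))$.

Let $P'$, $\xi$ and $\lambda$ be as in Lemma~\ref{lem:poles}. Choose $K_v$-invariant ultrametric norms with $\|\xi\|_v=1$. Then $-\lambda(H_{P'}(u))=\sum_v\log_q\|u^{-1}\xi\|_v$ and $H_P(u)=0$. Hence, for $a$ near $1$ and $\mu\in\bar c(F_S)$,
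\[
\lambda\big(Y_{P'}(a,u)-Y_P(a,u)\big)=\sum_{v\in S}\log_q\|W(a,\mu,\nu)\|_v .
\]
For each $P'$, the characters $\lambda$ that occur span the dual of $\fa_M$. So $w$ is a fixed polynomial in finitely many functions $\ell_{i,v}=\log_q\|W_i\|_v$, with each $W_i$ as in Lemma~\ref{lem:poles}. We extend the $W_i$ to regular functions on $A^\circ\times M\times N$.

For $j\ge0$, let $\Psi_{a,j}$ be the function obtained from \eqref{eq:Psi} by replacing each $\ell_{i,v}$ with $\max(\ell_{i,v},-j)$. It is defined for all $a$ near $1$, including $a=1$. If $f$ has level $n$ and support in a fixed compact set, the integrand has level $n+j+O(1)$ in $\mu$ and is $\ll\|f\|_\infty(1+j)^C$. The integrands for $j$ and $j+1$ differ only where some $\ell_{i,v}$ is less than $-j$. We cut this set according to the first such pair $(i,v)$, and apply Lemma~\ref{lem:noconc} with $X=N\times G$. This gives
\begin{equation}\label{eq:step}
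|D(\Psi_{a,j+1}-\Psi_{a,j})|\ll\|f\|_\infty(n+j)^Cq^{-\eps j}.
\end{equation}
Hence $D(\Psi_{a,j})$ converges as $j\to\infty$, uniformly for $a$ near $1$.

When every $t_\beta(a)$ is invertible, the $W_i(a,\cdot)$ have no zeros on $\bar c\times N$, so the limit is $J_M(D,a,f)$. On the other hand, for fixed $j$ we have $\Psi_{a,j}=\Psi_{1,j}$ once $a$ is close enough to $1$. Therefore the limit as $a\to1$ exists, and
\begin{equation}\label{eq:series}
J_M(D,f)=D(\Psi_{1,0})+\sum_{j\ge0}D(\Psi_{1,j+1}-\Psi_{1,j}).
\end{equation}

Put $e=I(c)$. By \eqref{eq:series}, $J_M(D,\cdot)$ is supported on $\bar e(F_S)$. Suppose now that $f$ is supported in $\{\rho_e\le q^{-m}\}$ with $m\le n$. The function
\[
(\mu,\nu,g)\mapsto\big(\phi_{e,i}(g^{-1}\mu\nu g)\big)_i
\]
is not identically zero on $c\times N\times G$, because $e$ meets $cN$. Apply Lemma~\ref{lem:noconc} to it at each $v\in S$. The first term of \eqref{eq:series} is then $\ll\|f\|_\infty n^Cq^{-\eps m}$, and the term with index $j$ is $\ll\|f\|_\infty(n+j)^Cq^{-\eps m}$. Take the geometric mean of the latter bound with \eqref{eq:step} and sum over $j$. This proves that $J_M(D,\cdot)$ is carried by $e$.

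It remains to compute $J_M(D,f^y)$. Replacing $f$ by $f^y$ replaces $Y(a,x)$ by $Y(a,xy)$. We have $Y_P(a,xy)=Y_P(a,x)-H_P(k_P(x)y)$, where $k_P(x)\in K_S$ is given by the Iwasawa decomposition. Apply \eqref{eq:product}, and in the term for $Q$ write $x=lu'k$ with $l\in M_Q(F_S)$, $u'\in N_Q(F_S)$ and $k\in K_S$. The subfamily $(Y_P(a,x))_{P\subset Q}$ is a translate of the family attached to $M_Q$ and $l$, since $r_\beta$ is defined in terms of $L_\beta$. The change of variables used in \eqref{eq:Psi}, applied to $u'$, now gives
\[
J_M(D,a,f^y)=\sum_{Q\in\cF(M)}J_M^{M_Q}(D,a,f_{Q,y}).
\]
We conclude by letting $a\to1$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first describe invariant distributions carried by a class with smooth centralisers.

\begin{lem}\label{lem:separable}
Let $D$ be an invariant distribution on $M(F_S)$ carried by $c$. Assume that the elements of $c$ have smooth centralisers. Then $D$ is a Radon measure concentrated on $c(F_S)$, and its total variation $|D|$ is carried by $c$. Moreover, $D$ is an absolutely convergent sum of multiples of invariant measures on $M(F_S)$-orbits in $c(F_S)$.
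\end{lem}
\begin{proof}
The morphism
\[
\{(g,\mu,\mu')\in M\times\bar c\times\bar c:\ g^{-1}\mu g=\mu'\}\longrightarrow\bar c\times\bar c
\]
is smooth over $c\times c$. So the orbits in $c(F_S)$ are open. On each of them, $D$ is either zero or a multiple of a positive invariant measure. Thus $D$ restricts to a Radon measure on $c(F_S)$, and $|D|=\zeta D$ there, for a function $\zeta$ of modulus $1$ that is constant on orbits.

By the Nullstellensatz, the ideal of the non-smooth locus of this morphism contains a power of each $\phi_{c,i}(\mu)\phi_{c,i'}(\mu')$. Apply Newton's lemma in the form of \cite[Lemme~1]{El} to the approximate solution $g=1$. It shows that, in a fixed compact open set $\omega$, two points of $c(F_S)$ with $\rho_c>q^{-m-1}$ are conjugate as soon as they are congruent modulo $K_n$ with $n\ge C(m+1)$.

It follows that $\zeta$ times the characteristic function of the shell $\omega\cap\{q^{-m-1}<\rho_c\le q^{-m}\}$ is the restriction to $\bar c(F_S)$ of a test function of level $O(m+1)$. By \eqref{eq:carried}, this shell has $|D|$-measure $\ll(m+1)^Cq^{-\eps m}$. Summing over $m$, we see that $|D|$ is finite on $\omega\cap c(F_S)$ and satisfies \eqref{eq:carried}. By \eqref{eq:pv}, $D$ is equal to its restriction to $c(F_S)$, extended by zero.
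\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We use induction on the dimension of $L$. For notational ease take $L=G$. The formula \eqref{eq:fine} forces the definition
\begin{equation}\label{eq:def}
\sa_e^G(f)=J_e(f)-\sum_{M\ne G}\frac{|W^M|}{|W^G|}\sum_{I(c)=e}J_M(\sa_c^M,f).
\end{equation}
The sum is finite. By Theorems~\ref{th:global}(3) and~\ref{th:local}, each term on the right is carried by $e$, and hence so is $\sa^G_e$.

We check invariance. The function $f_{G,y}$ is the average of $f$ under conjugation by $K_S$, and every term on the right of \eqref{eq:def} is invariant under such conjugation. Apply Theorem~\ref{th:global}(2), then \eqref{eq:fine} for the proper Levi subgroups, and then Theorem~\ref{th:local}. We get
\begin{align*}
J_e(f^y)-J_e(f)
&=\sum_{Q\ne G}\frac{|W^{M_Q}|}{|W^G|}\sum_{I(e')=e}J_{e'}^{M_Q}(f_{Q,y})\\
&=\sum_{M\ne G}\frac{|W^M|}{|W^G|}\sum_{I(c)=e}\ \sum_{Q\in\cF(M),\ Q\ne G}J_M^{M_Q}(\sa_c^M,f_{Q,y})\\
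&=\sum_{M\ne G}\frac{|W^M|}{|W^G|}\sum_{I(c)=e}\big(J_M(\sa_c^M,f^y)-J_M(\sa_c^M,f)\big).
\end{align*}
So $\sa_e^G$ is invariant. This proves existence and uniqueness.

By induction on \eqref{eq:def}, the distribution $\sa_c^M$ is zero unless the image of $c$ in $M/\!/M$ lies, away from $S$, in the image of $K^S\cap M(\A^S)$. If $J_M(\sa_c^M,f)\ne0$, this image also lies in a fixed compact set at the places of $S$. So only finitely many $c$ contribute, and summing \eqref{eq:fine} over $e$ gives (1).

If $e$ is rigid, the sum in \eqref{eq:def} is empty and $\kappa_e^T=\cK_{G,e}$. This gives (2).

For (3), we first show by induction that $\sa_e^G$ is supported on the closure $Z_e$ of the set of $G(F_S)$-conjugates of $e(F)$. If $f$ vanishes on $Z_e$, then $\cK_{G,e}=0$. By Theorem~\ref{th:global}(1), the quasi-polynomial $J_e^T(f)$ then tends to $0$ along rays in the positive chamber, so it is zero. By \eqref{eq:series} and the induction hypothesis, $J_M(\sa_c^M,\cdot)$ is supported on the closure of the set of conjugates of $c(F)N_P(F_S)$. This set lies in $Z_e$, because for $\mu\in c(F)$ the elements $\nu\in N_P(F)$ with $\mu\nu\in e$ are dense in $N_P(F_S)$. The assertion about supports follows.

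Now let $c\in\cC(M)$ have smooth centralisers, and put $D=\sa_c^M$. By Lemma~\ref{lem:separable},
\[
D=\sum_\gamma a^M(S,\gamma)\,D_\gamma ,
\]
where $D_\gamma$ is a positive invariant measure on the orbit of $\gamma$, and we keep only the non-zero terms. The orbits are open in $c(F_S)$, so by the previous paragraph those that occur meet $c(F)$. Each $D_\gamma$ is bounded by a multiple of $|D|$, and so it is carried by $c$.

Lemma~\ref{lem:noconc} applies to $|D|$. It shows that the set where some $\ell_{i,v}(1,\mu,\nu)$ is less than $-j$ has measure $\ll(1+j)^Cq^{-\eps j}$ for $d|D|\,d\nu$, on any compact set. Hence \eqref{eq:series} becomes the absolutely convergent integral
\[
J_M(D,f)=\int_{c(F_S)}\delta_P(\mu)^{1/2}\int_{K_S}\int_{N_P(F_S)}f(k^{-1}\mu\nu k)\,w(1,\mu,\nu)\,d\nu\,dk\,dD(\mu),
\]
and the same holds for each $D_\gamma$. Decomposing $c(F_S)$ into orbits proves (3).
\end{proof}

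\end{document}
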